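# Real simple modules are rigid: the multisegment crystal rule for every real module

Claude

*Autonomous unpublished manuscript*

**Abstract.** Vazirani's crystal rule computes, in terms of multisegments, the head of the module induced from a simple affine Hecke module and a character of $H_1$. We extend the rule from characters of $H_1$ to all real simple modules, and from type $A$ to the quiver Hecke categories attached to Weyl group elements of any symmetric Kac–Moody type. The main step is that the component of Lusztig's nilpotent variety attached to a real module has an open orbit. With Droschl's converse in type $A$, this proves the conjecture of Geiss–Schröer and Lapid–Mínguez that square-irreducibility is equivalent to rigidity.

## 1. Introduction

We work over $\mathbb C$. Write $M\circ N$ for the induction product and $M\nabla N$ for its head. A simple module $L$ is *real*, or *square-irreducible*, if $L\circ L$ is simple. In that case $L\nabla N$ and $N\nabla L$ are simple for every simple $N$ [KKKO15].

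### Previous results

For generic $q$, the simple modules $M_\Delta$ of the affine Hecke algebras with eigenvalues in $q^{\mathbb Z}$ are labelled by multisegments $\Delta$. Vazirani [Va, Theorem 3.1] computes $\tilde e_jM_\Delta$ by a signature rule. Equivalently, she computes $M_\Delta\nabla L$ when $L$ is the character $q^j$ of $H_1$. Her crystal results were extended to roots of unity in [AJL] and to general tensor products of crystals in [LW].

To replace $q^j$ by a larger module one uses geometry. Multisegments also label the irreducible components $Z_\Delta$ of the varieties of modules over the preprojective algebra. A component is *rigid* if it contains a module without self-extensions, that is, an open orbit. For components $Z,Z'$, the middle terms of the sequences $0\to Y'\to E\to Y\to0$, with $(Y,Y')$ generic in $Z\times Z'$, are dense in a component $Z*Z'$ [AL, Theorem 3.1]. When $Z'$ is a simple module, this operation is the signature rule.

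Geiss–Schröer [GS] and Lapid–Mínguez [LM18, Conjecture 1.1] conjectured that
$$M_\Delta\text{ is real}\iff Z_\Delta\text{ is rigid}.\tag{1.1}$$
Lapid and Mínguez also conjectured that $*$ always gives a simple quotient of the product [LM25, Conjecture 5.1, stated there for socles]. The best results I know are the following.

- Lapid and Mínguez proved (1.1) for regular multisegments [LM18], and then for multisegments without repeated segments [LM26]. They proved the head formula when one factor is rigid and of this kind [LM25, LM26].
- Droschl [Dr] proved in type $A$ that rigid implies real. He also proved the head formula, and a formula for poles of intertwiners, when one factor is rigid.
- Sakamoto [Sa] proved that real modules are cluster monomials when the associated cluster algebra has acyclic type.

These results leave open whether real implies rigid, and hence the head formula for a general real module.

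### Results

Let $\mathfrak g$ be a symmetric Kac–Moody algebra. Fix a Weyl group element $w$ and a reduced word for it, of length $r$. Let $\mathcal M$ be the associated monoidal category of modules over the symmetric quiver Hecke algebras [KKKO18]. Let $\mathcal C$ be the associated category of modules over the preprojective algebra, in the convention of [GLS11]. For finite type and $w=w_0$, these contain all the finite-dimensional (graded, respectively nilpotent) modules.

A *component* means an irreducible component of the variety of modules in $\mathcal C$ with a fixed dimension vector. Both the components and the simple objects of $\mathcal M$, up to grading shift, are labelled by Lusztig's PBW parameters in $\mathbb N^r$. Let $N\mapsto Z(N)$ be the resulting bijection.

We write $\hom$ and $\operatorname{ext}$ for the dimensions of $\operatorname{Hom}$ and $\operatorname{Ext}^1$, and also for their generic values on components. If $\Lambda(M,N)$ is the degree of the renormalized $R$-matrix $M\circ N\to N\circ M$, put
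$$h(M,N)=\tfrac12\big(\Lambda(N,M)+(\operatorname{wt}M,\operatorname{wt}N)\big).$$

**Theorem A.** *Let $L\in\mathcal M$ be a real simple module and let $N\in\mathcal M$ be any simple module.*

1. *$Z(L)$ is the orbit closure of a rigid module $R$. The ungraded class $[L]$ equals the dual semicanonical basis element $\varphi_R$.*
2. *$Z(N\nabla L)=Z(N)*Z(L)$ and $Z(L\nabla N)=Z(L)*Z(N)$.*
3. *$N\cong N'\nabla L$ for some simple $N'\in\mathcal M$ if and only if $R$ embeds in a generic module of $Z(N)$.*
4. *$h(L,N)=\hom(R,Z(N))$ and $h(N,L)=\hom(Z(N),R)$. In particular, $L\circ N$ is simple if and only if $\operatorname{ext}(R,Z(N))=0$.*

**Corollary B.** *The equivalence (1.1) holds for every multisegment. If $M_\Delta$ is real, then for every multisegment $\Delta'$,*
$$\operatorname{cosoc}\operatorname{Ind}(M_{\Delta'}\boxtimes M_\Delta)=M_{\Delta''},\qquad\text{where } Z_{\Delta''}=Z_{\Delta'}*Z_\Delta .$$

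Part 1 of the theorem is new already in type $A$. In that type, parts 2 and 4 could also be deduced from part 1 and [Dr]. Our proof of Theorem A does not use [Dr], covers all symmetric types, and does not assume that $L$ is a cluster monomial.

We do not prove that rigid implies real outside type $A$, and we do not treat two non-real factors. Unlike [Va], we assume characteristic zero.

### Method

A real module lies in a commuting family whose $g$-vectors span a full-dimensional cone. We show that a Donaldson–Thomas series has no wall-crossing inside this cone. This does not by itself exclude semistable modules, since their contributions might cancel. Here the potential has weight one for a torus action, and we show that this rules out cancellation. The cone therefore lies in a chamber of $\tau$-tilting theory, which supplies the rigid module.

The wall-crossing formalism is that of Reineke, Kontsevich–Soibelman, Nagao and Bridgeland [Re, KS, Na, Br]. The computation in Lemma 4.1 adapts one of Behrend–Bryan–Szendrői [BBS]. Lemmas 3.1 and 3.2 are variants of results in [KK, Sa], included with proofs.

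## 2. Quoted results and notation

### 2.1 Quiver Hecke modules

Weights are taken in the positive root lattice. Grading shifts are ignored, except in the graded Grothendieck ring. For simple $M,N$, the integer
$$\mathfrak d(M,N)=h(M,N)+h(N,M)-(\operatorname{wt}M,\operatorname{wt}N)$$
is nonnegative. The following facts are in [KKKO15] and [KKKO18, §§3–4]. In them $L,L',M,N,N_1,N_2$ are simple.

**(M1)** There is a duality that fixes simple modules and sends $M\circ N$ to $N\circ M$. Now let $L$ be real.

- The heads $L\nabla N$ and $N\nabla L$ are simple and occur once as composition factors. Each of them determines $N$.
- $L\circ N$ is simple if and only if $L\circ N\cong N\circ L$, if and only if $\mathfrak d(L,N)=0$. We then say that $L$ and $N$ *commute*.
- If they do not commute, every composition factor $N'$ of $L\circ N$ has $\mathfrak d(L,N')<\mathfrak d(L,N)$.
- A product of pairwise commuting real modules is real.

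**(M2)** If $N$ is a composition factor of $N_1\circ N_2$, then $h(M,N)\le h(M,N_1)+h(M,N_2)$. Equality holds if $N_1\circ N_2$ is simple. The same holds in the other argument.

**(M3)** If $L,L'$ are real and commute, then
$$h(L',N\nabla L)=h(L',N)+h(L',L),\qquad h(L\nabla N,L')=h(L,L')+h(N,L').$$

### 2.2 Preprojective modules

We refer to [BIRSc, GLS11, GLS12]. The category $\mathcal C$ is closed under extensions and quotients. It is Frobenius and stably 2-Calabi–Yau. Its modules form open subsets of Lusztig's nilpotent varieties. Crawley-Boevey's formula reads
$$\operatorname{ext}(X,Y)=\hom(X,Y)+\hom(Y,X)-(\underline{\dim}X,\underline{\dim}Y).\tag{2.1}$$

A basic cluster-tilting module $V=\bigoplus_{j=1}^rV_j$ has the following properties.

- For $Y\in\mathcal C$, we have $\operatorname{ext}(V,Y)=0$ if and only if $Y\in\operatorname{add}V$.
- The matrix $(\hom(V_i,V_j))$ is unimodular.
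- Every $Y\in\mathcal C$ has a resolution $0\to V^1\to V^0\to Y\to0$ and a coresolution $0\to Y\to\check V^0\to\check V^1\to0$ by modules of $\operatorname{add}V$.

The indices of the projective-injective summands are called *frozen*. Let $J$ be the set of the other indices.

Let $T$ be the standard cluster-tilting module of the reduced word. Call $V$ *reachable* if it is obtained from $T$ by mutations. The quiver of such a $V$ has no loops. Mutation at $k\in J$ replaces $V_k$ by a module $V_k^*$ with $\operatorname{ext}(V_k,V_k^*)=1$. There are nonsplit sequences
$$0\to V_k\to V'\to V_k^*\to0,\qquad 0\to V_k^*\to V''\to V_k\to0,$$
with $V',V''\in\operatorname{add}(V/V_k)$. They give
$$\hom(V_j,V'')-\hom(V_j,V')=-\delta_{jk}.\tag{2.2}$$
The module $T^-$, obtained from $T$ by replacing each $T_k$ ($k\in J$) by its cosyzygy $\Omega^{-1}T_k$, is reachable [GLS11, §13].

Let $\varepsilon_1,\dots,\varepsilon_r$ be the standard basis of $\mathbb Z^r$. Define a unimodular bilinear form and a weight map by
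$$h(\varepsilon_i,\varepsilon_j)=\hom(T_i,T_j),\qquad \operatorname{wt}\varepsilon_j=\underline{\dim}T_j .$$
For $Y\in\mathcal C$, define $g(Y)\in\mathbb Z^r$ by $h(\varepsilon_j,g(Y))=\hom(T_j,Y)$. Define $B:\mathbb Z^J\to\mathbb Z^r$ by $B\varepsilon_k=g(T'')-g(T')$, using the mutation of $T$ at $k$. Write $a\cdot d=\sum_{k\in J}a_kd_k$. Since $\operatorname{wt}Bd=0$, equations (2.1) and (2.2) give
$$h(a,b)+h(b,a)=(\operatorname{wt}a,\operatorname{wt}b),\qquad h(Bd,a)=-h(a,Bd)=a\cdot d.\tag{2.3}$$
In particular, $B$ is injective.

Applying $\operatorname{Hom}(-,Y)$ to a $T$-resolution of $X$ gives $h(g(X),g(Y))\le\hom(X,Y)$. Adding the inequality with $X,Y$ exchanged shows that equality holds when $\operatorname{ext}(X,Y)=0$. Hence the $g(V_j)$ form a basis of $\mathbb Z^r$ for every cluster-tilting $V$. Put
$$p_V(Y)=g(V^0)-g(V^1),\qquad \check p_V(Y)=g(\check V^0)-g(\check V^1).$$
These vectors are characterized by
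$$\hom(R,Y)=h(g(R),p_V(Y)),\quad \hom(Y,R)=h(\check p_V(Y),g(R))\qquad(R\in\operatorname{add}V).\tag{2.4}$$
Every map $T\to T^-$ factors through a projective of $\mathcal C$, because $T$ is rigid. So $\operatorname{Hom}(T,-)$ is exact on $T^-$-coresolutions, and
$$p_T(Y)=g(Y)=\check p_{T^-}(Y).\tag{2.5}$$
Also, for $k\in J$, we have $g(T_k^-)\equiv-\varepsilon_k$ modulo the frozen coordinates.

**(A1)** The functions $\varphi_X$, $X\in\mathcal C$, span a polynomial algebra $\mathcal A$, graded by dimension vectors. They satisfy $\varphi_{X\oplus Y}=\varphi_X\varphi_Y$. Their generic values $\varphi_Z$ on the components form a basis of $\mathcal A$ [GLS11]. Moreover, by [GLS07],
$$\operatorname{ext}(X,Y)\,\varphi_X\varphi_Y=\int_{\mathbb P\operatorname{Ext}^1(X,Y)}\varphi_E\,d\chi+\int_{\mathbb P\operatorname{Ext}^1(Y,X)}\varphi_{E'}\,d\chi ,$$
where $E,E'$ are the middle terms and $\chi$ is the Euler characteristic.

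For $a=\sum a_jg(V_j)$, write $\varphi_V^a=\prod\varphi_{V_j}^{a_j}$.

**(A2)** [GLS12, Theorem 4] If $V$ is reachable, then
$$\varphi_X=\sum_d\chi\big(\operatorname{Gr}_d\operatorname{Ext}^1(V,X)\big)\,\varphi_V^{a(d)},\qquad h(g(V_j),a(d))=\hom(V_j,X)-d_j .$$
Here $\operatorname{Gr}_d$ is the variety of submodules of dimension vector $d$. For $V=T$ we have $a(d)=g(X)+Bd$.

**(A3)** [BIRSm, §6], [ART] The finite-dimensional algebra $A=\underline{\operatorname{End}}(T)^{\rm op}$ is the Jacobian algebra of a quiver with potential $(Q,W)$ on the vertex set $J$. The arrows can be given degrees $0$ and $1$ so that $W$ has degree $1$ and every oriented cycle has positive degree.

Explicitly, the vertices of $Q$ are positions in the reduced word. The arrows between positions with equal letters form no cycle. Each term of $W$ consists of such arrows, one arrow from a letter $i$ to a different letter $j$, and one arrow back. Order the letters, and give degree $1$ exactly to the arrows that decrease the letter. With this grading the completed and uncompleted Jacobian algebras agree, since the former is finite-dimensional.

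We have $(B\varepsilon_k)_j=\#\{k\to j\}-\#\{j\to k\}$ for $j,k\in J$. So the Euler form $\langle d,d'\rangle=\sum_jd_jd'_j-\sum_{j\to k}d_jd'_k$ satisfies
$$h(Bd,Bd')=\langle d,d'\rangle-\langle d',d\rangle.\tag{2.6}$$

### 2.3 The link between the two categories

Let $\mathcal T$ be the quantum torus over $\mathbb Z[t^{\pm1/2}]$ with basis $x^a$, $a\in\mathbb Z^r$, and product
$$x^ax^b=t^{(h(a,b)-h(b,a))/2}x^{a+b}.$$
Put $y^d=x^{Bd}$. By (2.3) and (2.6),
$$y^dx^a=t^{a\cdot d}x^{a+Bd}=t^{2a\cdot d}x^ay^d,\qquad y^dy^{d'}=t^{\langle d,d'\rangle-\langle d',d\rangle}y^{d+d'}.\tag{2.7}$$
Let $\widehat{\mathcal T}$ be the ring of series over $\mathbb Q(t^{1/2})$ supported on finite unions of sets $a+B\mathbb N^J$. Let $\mathcal G$ be the group of series $\sum_{d\in\mathbb N^J}c_dy^d$ with $c_0=1$.

**(L1)** [GLS13, KKKO18] Let $K$ be the graded Grothendieck ring of $\mathcal M$, with a square root of the grading parameter $t$ adjoined. It is the quantum cluster algebra in $\mathcal T$ with exchange matrix $B$, with frozen variables not inverted. Its complexified specialization at $t^{1/2}=1$ is $\mathcal A$.

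For each reachable $V$, the corresponding quantum cluster consists, up to powers of $t^{1/2}$, of the classes of commuting real modules $M(V_j)$ with $[M(V_j)]=\varphi_{V_j}$. The modules $M_j=M(T_j)$ satisfy $h(M_i,M_j)=h(\varepsilon_i,\varepsilon_j)$. The frozen ones commute with all simple objects of $\mathcal M$.

**(L2)** [KK, §3], [GLS11] If $N$ has PBW parameter $c$, put $g(N)=\sum_kc_k(\varepsilon_k-\varepsilon_{k^-})$. Here $k^-$ is the preceding position with the same letter, and $\varepsilon_{k^-}=0$ if there is none. Then $h(M_j,N)=h(\varepsilon_j,g(N))$, and $g(N)$ is the generic value of $g$ on $Z(N)$.

Thus $g$ is injective on simple modules and on components. Its image $\Gamma$ is the monoid generated by a basis of $\mathbb Z^r$. So $\Gamma$ is *saturated*: if $a\in\mathbb Z^r$ and $na\in\Gamma$ for some $n\ge1$, then $a\in\Gamma$. By (M2), $g$ is additive on products that are simple.

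### 2.4 Stability and general presentations

For $\theta\in\mathbb R^r$, a representation $D$ of $Q$ is *$\theta$-semistable* if $\theta\cdot\underline{\dim}D=0$ and $\theta\cdot\underline{\dim}D'\le0$ for all subrepresentations $D'$. For a cluster-tilting $V$, put
$$\sigma_V=\Big\{\sum_jc_jg(V_j): c_j\in\mathbb R,\ c_j>0\text{ for }j\in J\Big\}.$$
Cluster-tilting modules correspond to support $\tau$-tilting pairs of $A$ [AIR, §4]. In these terms we have the following.

**(S1)** [As, §3] For $\theta\in\sigma_V$ there is no nonzero $\theta$-semistable $A$-module. Conversely, every connected open set of vectors $\theta$ with this property lies in $\sigma_V$ for some cluster-tilting $V$.

**(S2)** [Ja], [BST, §3] Let $V$ be reachable, and let $\theta$ lie in the relative interior of the facet $c_k=0$ of $\sigma_V$. Then the $\theta$-semistable $A$-modules are the direct sums of copies of one stable module. Its dimension vector $d$ satisfies $g(V_j)\cdot d=\pm\delta_{jk}$.

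Indeed, $\tau$-tilting reduction identifies the semistable category with the modules over a nonzero quotient of $\operatorname{End}(V^+)/(e_j:j\ne k)$, where $V^+$ is $V$ or its mutation at $k$. This algebra is $\mathbb C$, since there are no loops.

**(F)** [Fei, Theorem 3.6] Let $G$ be a finite-dimensional module over a finite-dimensional algebra, and let $P_0,P_1$ be finitely generated projectives. For all sufficiently divisible $n$, a general map $P_1^n\to P_0^n$ induces a map $\operatorname{Hom}(P_0^n,G)\to\operatorname{Hom}(P_1^n,G)$ whose kernel has dimension
$$n\max_{G'\subseteq G}\big(\hom(P_0,G')-\hom(P_1,G')\big).$$
Common summands of $P_0$ and $P_1$ are harmless, since they split off a general map.

## 3. Laurent expansions

A *full family* is a finitely generated monoid $\mathcal S$, under $\circ$, of pairwise commuting real modules such that $g(\mathcal S)$ generates the group $\mathbb Z^r$. The $M_j$ generate a full family $\mathcal S_T$.

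**Lemma 3.1.** *The graded class of each simple $N$ has a rescaling $b_N$, by a power of $t^{1/2}$, that lies in $x^{g(N)}\mathcal G$. Moreover, let $\mathcal S$ be a full family.*

(a) *$h(S,S')=h(g(S),g(S'))$ for $S,S'\in\mathcal S$.*

(b) *There are unique vectors $p_{\mathcal S}(N),\check p_{\mathcal S}(N)\in\mathbb Z^r$ such that, for all $S\in\mathcal S$,*
$$h(S,N)=h(g(S),p_{\mathcal S}(N)),\qquad h(N,S)=h(\check p_{\mathcal S}(N),g(S)).\tag{3.1}$$
*Both maps are injective. They satisfy $p_{\mathcal S}(N\nabla S)=p_{\mathcal S}(N)+g(S)$ and $\check p_{\mathcal S}(S\nabla N)=\check p_{\mathcal S}(N)+g(S)$.*

(c) *There is a unique algebra embedding $\iota_{\mathcal S}:K\to\widehat{\mathcal T}$ with $\iota_{\mathcal S}(b_S)=x^{g(S)}$ for all $S\in\mathcal S$. The element $\iota_{\mathcal S}(b_N)$ is a Laurent polynomial in $x^{g(N)}\mathcal G$ with coefficients in $\mathbb N[t^{\pm1/2}]$. Its exponents include $p_{\mathcal S}(N)$ and $\check p_{\mathcal S}(N)$.*

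(d) *For every exponent $a$ of $\iota_{\mathcal S}(b_N)$ and every simple $N'$,*
$$h(a,p_{\mathcal S}(N'))\le h(N,N'),\qquad h(\check p_{\mathcal S}(N'),a)\le h(N',N).$$

*Proof.* Let $S_1$ be the product of a finite set of generators. By (M1) and (M2), for large $n$ every composition factor $N_1$ of $N\circ S_1^{\circ n}$ commutes with $S_1$. Since $\mathfrak d$ is nonnegative and additive, $N_1$ then commutes with all of $\mathcal S$. For large $m$, the simple module $N_1\circ S_1^{\circ m}$ has its $g$-vector in $g(\mathcal S)$, so it belongs to $\mathcal S$. Thus, for every large power $S_0$ of $S_1$, all composition factors of $N\circ S_0$ lie in $\mathcal S$. By duality, $S_0\circ N$ has the same factors.

Fix such an $S_0$. Let $\Sigma(N)$ be the set of vectors $g(S')-g(S_0)$, where $S'$ runs over these factors. Define two of its elements by
$$p_{\mathcal S}(N)=g(N\nabla S_0)-g(S_0),\qquad \check p_{\mathcal S}(N)=g(S_0\nabla N)-g(S_0).$$
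By (M2), there is a bilinear form $h'$ on $\mathbb Z^r$ with $h'(g(S),g(S'))=h(S,S')$ on $\mathcal S$. With $h'$ as the lattice form, (3.1) follows from (M3). With the same form, (d) holds for $a\in\Sigma(N)$, because (M2) gives
$$h'(g(S')-g(S_0),p_{\mathcal S}(N'))=h(S',N')-h(S_0,N')\le h(N,N'),$$
and similarly in the other order.

For $\mathcal S_T$ we have $h'=h$ and $p_{\mathcal S_T}=g$, by (L1) and (L2). Hence $h(g(N),g(N'))\le h(N,N')$ for all simple $N,N'$. If $\mathfrak d(N,N')=0$, adding the inequalities for the two orders and using (2.3) forces equality. This proves (a), so $h'=h$ for every full family.

The vectors in (3.1) are therefore unique, and independent of $S_0$. Injectivity follows from (M1), by using the same $S_0$ for two modules. The remaining formulas in (b) follow from (M3).

Next take $\mathcal S=\mathcal S_T$ and $a\in\Sigma(N)$. By (d) with $N'=M_j$,
$$h(\varepsilon_j,a)\le h(M_j,N),\qquad h(a,\varepsilon_j)\le h(N,M_j).$$
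For frozen $j$ both are equalities, because $\mathfrak d(M_j,N)=0$. By (2.3), $a\in g(N)+B\mathbb N^J$. Since $N\nabla S_0$ has multiplicity one, the rescaling $b_N$ exists.

Finally, return to a general $\mathcal S$. Comparing leading terms shows that the $b_S$ multiply exactly as the $x^{g(S)}$ do. So $x^{g(S)}\mapsto b_S$ extends to a homomorphism $\Psi:\mathcal T\to\widehat{\mathcal T}$ with $\Psi(x^a)\in x^a\mathcal G$. By unitriangularity, $\Psi$ extends to an automorphism of $\widehat{\mathcal T}$ preserving each $x^a\mathcal G$. Put $\iota_{\mathcal S}=\Psi^{-1}|_K$.

The product $b_Nb_{S_0}$ is a combination of the $b_{S'}$ with coefficients in $\mathbb N[t^{\pm1/2}]$. This gives uniqueness and positivity, and shows that the set of exponents of $\iota_{\mathcal S}(b_N)$ is $\Sigma(N)$. ∎

By positivity, the exponents do not change when we set $t^{1/2}=1$. Taking $N'=S\in\mathcal S$ in (d) gives
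$$h(S,N)=\max_ah(g(S),a),\qquad h(N,S)=\max_ah(a,g(S)),\tag{3.2}$$
where $a$ runs over the exponents of $\iota_{\mathcal S}(b_N)$. The maxima are attained at $p_{\mathcal S}(N)$ and $\check p_{\mathcal S}(N)$, respectively.

For reachable $V$, comparing leading terms with (A2) gives $g(M(V_j))=g(V_j)$. So the $M(V_j)$ generate a full family. We write $\iota_V,p_V,\check p_V$ for its data. For $V=T^-$, the exponents of $\iota_{T^-}(b_N)$ have the form $g(N)+Bd$ with $d\ge0$, and $g(T_j^-)\cdot d\le0$. By (2.3) and (3.2),
$$p_T(N)=g(N)=\check p_{T^-}(N).\tag{3.3}$$

**Lemma 3.2.** *Every real module $L$ belongs to a full family.*

*Proof.* Write $L^n=L^{\circ n}$ and put $L_k=L^n\nabla M_k$. We have $L^n\nabla M_k=L\nabla(L^{n-1}\nabla M_k)$. So by (M1) and (M2), we may fix $n$ such that every $L_k$ commutes with $L$. For all $j,k$ there are surjections
$$L^{2n}\circ(M_j\circ M_k)\twoheadrightarrow L^n\circ L_j\circ M_k\cong L_j\circ L^n\circ M_k\twoheadrightarrow L_j\circ L_k .$$
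Hence $L_j\circ L_k$ has the simple head $L^{2n}\nabla(M_j\circ M_k)$, which occurs once as a composition factor. The product $L_k\circ L_j$ has the same head. By duality this module also embeds in $L_j\circ L_k$, so $L_j\circ L_k$ is simple.

The $L_k$ are therefore real and commute pairwise. By (M3) and (L2), $g(L_k)=ng(L)+\varepsilon_k$. Thus $L,L_1,\dots,L_r$ generate a full family. ∎

We also need an additive version of Lemma 3.1 that does not assume reachability. For any cluster-tilting $V$, the $\varphi_{V_j}$ are algebraically independent, because their leading exponents $g(V_j)$ in the cluster $T$ are linearly independent.

**Lemma 3.3.** *Let $V$ be cluster-tilting and $X\in\mathcal C$. Then $\varphi_X$ is a finite sum $\sum c_a\varphi_V^a$, and $c_a=1$ for $a=p_V(X)$ and for $a=\check p_V(X)$. If $c_a\ne0$, then for all $Y\in\mathcal C$,*
$$h(a,p_V(Y))\le\hom(X,Y),\qquad h(\check p_V(Y),a)\le\hom(Y,X).$$

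*Proof.* We use induction on $\operatorname{ext}(V,X)$. If it is zero, the claim is (2.4). Otherwise choose $R=V_k$ with $e=\operatorname{ext}(R,X)>0$. Consider nonsplit sequences
$$0\to R\to E\to X\to0,\qquad 0\to X\to E'\to R\to0 .$$
For either middle term, the dimension of $\operatorname{Hom}$ to or from any module is at most that for $R\oplus X$. Since the sequences do not split,
$$\hom(E,R)<\hom(R\oplus X,R),\qquad \hom(R,E')<\hom(R,R\oplus X).$$
By (2.1), the induction hypothesis applies to $E$ and $E'$. The formula in (A1) for $e\,\varphi_R\varphi_X$ now gives the Laurent expansion and the two inequalities.

The functor $\operatorname{Hom}(V,-)$ is exact on the first sequence, so $p_V(E)=p_V(X)+g(R)$. This exponent has coefficient $1$ in every $\varphi_E$. It does not occur in any $\varphi_{E'}$, because
$$h(g(R),p_V(X)+g(R))=\hom(R,R\oplus X)>\hom(R,E').$$
Since $\chi(\mathbb P^{e-1})=e$, we get $c_{p_V(X)}=1$. Exchanging the roles of the two sequences gives $c_{\check p_V(X)}=1$. ∎

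## 4. A series that detects every wall

Let $P(X)\in\mathbb Z[t]$ be the virtual Poincaré polynomial of a complex variety $X$. It is additive and multiplicative, and $P(\mathbb A^1)=t^2$. If $X$ is nonempty, its leading coefficient is positive.

Suppose $\mathbb C^*$ acts on $X$, and let $f$ be a regular function of *weight one*, meaning $f(s\cdot z)=sf(z)$. Put
$$[X,f]=P(f^{-1}(0))-P(f^{-1}(1)).$$
This is additive in $X$, and
$$[X\times X',f+f']=[X,f]\,[X',f'].\tag{4.1}$$
To see this, note that $X\setminus f^{-1}(0)\cong f^{-1}(1)\times\mathbb C^*$. Write $u_i=P(f^{-1}(i))$, and define $u_i'$ likewise. The fibres of $f+f'$ over $0$ and $1$ then have polynomials
$$u_0u_0'+(t^2-1)u_1u_1',\qquad u_0u_1'+u_1u_0'+(t^2-2)u_1u_1',$$
whose difference is $(u_0-u_1)(u_0'-u_1')$.

**Lemma 4.1.** *Let $X$ be smooth and quasi-projective, and suppose $\lim_{s\to0}s\cdot z$ exists for every $z\in X$. Let $f$ have weight one and critical scheme $C$.*

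(a) *$[X,f]=0$ if and only if $C$ is empty.*

(b) *If $C$ is smooth of pure codimension $c$, then $[X,f]=t^cP(C)$.*

*Proof.* By [BB], $X$ is the disjoint union of the attracting sets of the components $F$ of the fixed locus. Zariski-locally on $F$, the attracting set is equivariantly a product of $F$ with a vector space having only positive weights. Let $n_F$ be the dimension of this space.

On the fibre over $z\in F$, the function $f$ has weight one, so it is a linear form in the weight-one coordinates. The differential $df_z$ vanishes on all other weight spaces of $T_zX$. Hence this linear form is zero exactly when $z\in C$.

Over $F\setminus C$, the level sets $f=0$ and $f=1$ are affine bundles of the same rank, and their contributions cancel. Over $F\cap C$, the function vanishes identically. Therefore
$$[X,f]=\sum_Ft^{2n_F}P(F\cap C).$$
Every nonzero summand has positive leading coefficient. If $C$ is nonempty, it contains a fixed point, since it is closed and invariant. This proves (a).

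In case (b), at a fixed point $z\in C$ the Hessian is nondegenerate on $T_zX/T_zC$. It pairs weight $m$ with weight $1-m$, so exactly $c/2$ of these weights are positive. Comparing the last formula with the decomposition of $C$ into attracting sets gives (b). ∎

For $\theta\in\mathbb Q^r$, let $\mathcal G_\theta^+$, $\mathcal G_\theta^0$, $\mathcal G_\theta^-$ be the subgroups of $\mathcal G$ whose nonconstant terms $y^d$ have $\theta\cdot d$ positive, zero, negative, respectively. By induction on $|d|=\sum d_j$, each element of $\mathcal G$ has a unique factorization in $\mathcal G_\theta^+\mathcal G_\theta^0\mathcal G_\theta^-$.

Let $\operatorname{Rep}_d$ be the affine space of representations of $Q$, without relations, of dimension vector $d$. Let $\mathbb C^*$ act by rescaling the arrows of degree one in (A3). This action preserves subrepresentations. The function $W_d=\operatorname{tr}W$ has weight one, and its critical scheme is the scheme of $A$-modules. Define
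$$\mathbb E=\sum_d t^{\langle d,d\rangle}\frac{[\operatorname{Rep}_d,W_d]}{P(GL_d)}\,y^d\in\mathcal G,\tag{4.2}$$
and write its factorization as $\mathbb E=\mathbb E_\theta^+\mathbb E_\theta^0\mathbb E_\theta^-$.

Let $\mathbf e(z)$ be the power series with $\mathbf e(0)=1$ and $\mathbf e(t^2z)=(1+tz)\mathbf e(z)$.

**Proposition 4.2.** *Let $\theta\in\mathbb Q^r$.*

(a) *$\mathbb E_\theta^0=1$ if and only if there is no nonzero $\theta$-semistable $A$-module.*

(b) *If the $\theta$-semistable $A$-modules are the direct sums of copies of one stable module $D$, of dimension vector $d$, then $\mathbb E_\theta^0=\mathbf e(y^d)$.*

*Proof.* For a constructible class $\mathcal X$ of representations, invariant under isomorphism and under $\mathbb C^*$, define $\mathbb E(\mathcal X)$ by restricting (4.2) to $\mathcal X$.

Consider pairs consisting of a representation and a subrepresentation in $\mathcal X_d$, with quotient in $\mathcal Y_{d'}$. They form a Zariski-locally trivial bundle over a product of Grassmannians, whose polynomial is
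$$\frac{P(GL_{d+d'})}{P(GL_d)P(GL_{d'})\,t^{2\sum d_jd_j'}}.$$
The fibre is $\mathcal X_d\times\mathcal Y_{d'}\times\mathbb A^m$ with $m=\sum_{j\to k}d'_jd_k$, and on it the potential is $W_d+W_{d'}$. By (4.1) and (2.7), the generating series of these pairs, normalized as in (4.2), is $\mathbb E(\mathcal X)\mathbb E(\mathcal Y)$.

Every representation has a unique three-step Harder–Narasimhan filtration. In the bottom piece, all nonzero quotients have $\theta>0$. The middle piece is $\theta$-semistable. In the top piece, all nonzero subrepresentations have $\theta<0$. The product formula and uniqueness of factorization show that $\mathbb E_\theta^0=\sum c_dy^d$ is the series of the $\theta$-semistable representations of $Q$.

Now consider pairs $(D,v)$, with $D$ semistable of dimension vector $d$ and $v\in\bigoplus_jD_j$. Call the pair *cyclic* if no proper subrepresentation with $\theta=0$ contains $v$. By [ER, §3], the cyclic pairs form a principal $GL_d$-bundle over a smooth variety $H_d$, which is projective over $\operatorname{Rep}_d/\!/GL_d$. If nonempty, $H_d$ has dimension $|d|-\langle d,d\rangle$.

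Any pair $(D,v)$ has a unique smallest subrepresentation with $\theta=0$ containing $v$. The same count as above therefore gives
$$\sum_dt^{2|d|}c_dy^d=\Phi\cdot\mathbb E_\theta^0,\qquad \Phi=\sum_dt^{\langle d,d\rangle}[H_d,W_d]\,y^d .\tag{4.3}$$
This identity determines $\Phi$ from $\mathbb E_\theta^0$. It also determines $\mathbb E_\theta^0$ from $\Phi$ recursively, since $t^{2|d|}\ne1$ for $d\ne0$. In particular, $\mathbb E_\theta^0=1$ if and only if $\Phi=1$.

The invariant functions on $\operatorname{Rep}_d$ are generated by traces along oriented cycles, by the theorem of Le Bruyn and Procesi. These have positive weight by (A3). So $\mathbb C^*$ contracts $\operatorname{Rep}_d/\!/GL_d$ to a point. By projectivity, all limits as $s\to0$ exist in $H_d$, and Lemma 4.1 applies.

The critical points in $H_d$ are the cyclic pairs in which $D$ is an $A$-module. If a nonzero semistable $A$-module exists, then a stable one exists, and it is cyclic with any $v\neq0$. Lemma 4.1(a) now proves (a).

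In case (b), we have $\operatorname{Ext}^1_A(D,D)=0$, because semistable modules are closed under extensions. By Voigt's lemma, the scheme of $A$-modules is smooth along the orbit of $D\otimes\mathbb C^k$. A vector $v\in D\otimes\mathbb C^k$ gives a cyclic pair exactly when it has rank $k$.

The critical scheme in $H_{kd}$ is therefore the Grassmannian $\operatorname{Gr}(k,|d|)$, of codimension $k^2-k^2\langle d,d\rangle$. For other dimension vectors it is empty. Lemma 4.1(b) and the Gaussian binomial theorem give
$$\Phi=\sum_kt^{k^2}\binom{|d|}{k}_{t^2}y^{kd}=\prod_{j=1}^{|d|}(1+t^{2j-1}y^d).$$
The series $\mathbf e(y^d)$ satisfies (4.3) with this $\Phi$, which proves (b). ∎

The next statement is the familiar relation between Donaldson–Thomas series and mutation [KS, Na]. We prove it in our normalization. Write $\operatorname{Ad}(u)b=ubu^{-1}$.

**Proposition 4.3.** *$\iota_{T^-}(b)=\mathbb E\,b\,\mathbb E^{-1}$ for all $b\in K$.*

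*Proof.* We first describe how $\mathbb E_\theta^-$ varies. Work modulo the terms with $|d|>m$. Along a segment with rational endpoints, the signs of the remaining numbers $\theta\cdot d$ change at only finitely many points, all rational. Also $\mathcal G_\theta^\pm\subseteq\mathcal G_{\theta'}^\pm$ for $\theta'$ near $\theta$. Since $m$ is arbitrary, (S1), (S2) and Proposition 4.2 give two conclusions.

- $\mathbb E_\theta^-$ has a constant value $\mathbb E_V^-$ on the rational points of $\sigma_V$.
- On crossing a facet as in (S2), from $\theta\cdot d>0$ to $\theta\cdot d<0$, it is multiplied on the left by $\mathbf e(y^d)$.

We show by induction that $\iota_V=\operatorname{Ad}(\mathbb E_V^-)$ on $K$ for every reachable $V$. For $V=T$, both sides are the inclusion.

Assume the claim for $V$. Let $V^*$ be its mutation at $k$, let $b^*=b_{M(V_k^*)}$, and let $d$ be as in (S2). The quantum exchange relation gives
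$$\iota_V(b^*)=x^{g(V')-g(V_k)}+x^{g(V'')-g(V_k)}.$$
Pairing with the $g(V_j)$ and using (2.2), (2.3) and (S2) shows that $g(V'')-g(V')=\pm Bd$. By Lemma 3.1(c), it follows that $\iota_V(b^*)=x^a+x^{a+Bd}$ with $a=g(V_k^*)$.

Put $\epsilon=a\cdot d=-g(V_k)\cdot d\in\{\pm1\}$. By (2.7) and the definition of $\mathbf e$,
$$\operatorname{Ad}(\mathbf e(y^d)^\epsilon)\,x^a=x^a(1+t^\epsilon y^d)=x^a+x^{a+Bd}.$$
The crossing rule gives $\mathbb E_{V^*}^-=\mathbf e(y^d)^{-\epsilon}\mathbb E_V^-$. Hence $\operatorname{Ad}(\mathbb E_{V^*}^-)b^*=x^a$. For $j\ne k$, the monomial $x^{g(V_j)}$ commutes with $y^d$. The uniqueness in Lemma 3.1(c) now gives the claim for $V^*$.

For $\theta\in\sigma_{T^-}$, all coordinates indexed by $J$ are negative. So $\mathbb E_{T^-}^-=\mathbb E$. ∎

## 5. Proof of Theorem A, part 1

Let $L$ be real, and choose a full family $\mathcal S\ni L$ by Lemma 3.2. Let $\sigma$ be the interior of the convex cone spanned by $g(\mathcal S)$. It is nonempty. Fix any rational $\theta\in\sigma$.

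**Step 1: signs of exponents.** Let $S,S'\in\mathcal S$ and put $g=g(S)$. Suppose $g+Bd$ is an exponent of $b_S$. Lemma 3.1(d) for $T$, together with (3.3) and Lemma 3.1(a), gives
$$h(g+Bd,g(S'))\le h(S,S')=h(g,g(S')).$$
By (2.3) this says $g(S')\cdot d\le0$. Similarly, if $g+Bd$ is an exponent of $\iota_{T^-}(b_S)$, then
$$h(g(S'),g+Bd)\le h(S',S)=h(g(S'),g),$$
so $g(S')\cdot d\ge0$.

For $d\ne0$, these inequalities become strict at the interior point $\theta$. By Proposition 4.3,
$$b_S=x^gF^-,\qquad \iota_{T^-}(b_S)=\mathbb E\,b_S\,\mathbb E^{-1}=x^gF^+,\qquad F^\pm\in\mathcal G_\theta^\pm.\tag{5.1}$$

**Step 2: there are no walls in $\sigma$.** Let $\kappa=\operatorname{Ad}(x^{-g})$. It multiplies $y^d$ by $t^{2g\cdot d}$, so it preserves the three subgroups of $\mathcal G$. From (5.1) we get $\kappa(\mathbb E)F^-=F^+\mathbb E$, that is,
$$\kappa(\mathbb E_\theta^+)\cdot\kappa(\mathbb E_\theta^0)\cdot\big(\kappa(\mathbb E_\theta^-)F^-\big)=\big(F^+\mathbb E_\theta^+\big)\cdot\mathbb E_\theta^0\cdot\mathbb E_\theta^- .$$
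Uniqueness of factorization gives $\kappa(\mathbb E_\theta^0)=\mathbb E_\theta^0$. So every $y^d$ occurring in $\mathbb E_\theta^0$ has $g(S)\cdot d=0$ for all $S\in\mathcal S$. Since the family is full, $\mathbb E_\theta^0=1$.

By Proposition 4.2(a), no nonzero $A$-module is semistable for a rational point of $\sigma$. The set of $\theta$ for which a given module is semistable is a rational polyhedral cone, so the same holds at every point of $\sigma$. By (S1), $\sigma\subseteq\sigma_U$ for some cluster-tilting module $U$.

**Step 3: rigidity.** For $S\in\mathcal S$, write $g(S)=\sum c_jg(U_j)$. The $c_j$ are integers, and $c_j\ge0$ for $j\in J$. Put
$$R_S=\bigoplus_jU_j^{\max(c_j,0)},\qquad I=\bigoplus_jU_j^{\max(-c_j,0)}.$$
Then $R_S$ is rigid and $I$ is projective-injective.

Extensions with $I$ split. So by [AL, Theorem 3.1], the modules $Y\oplus I$, with $Y$ generic in $Z(S)$, are dense in a component. Its generic $g$-vector is $g(S)+g(I)=g(R_S)$. By (L2), this component is the closure of the open orbit of $R_S$. Thus $Y\oplus I\cong R_S$ for generic $Y$.

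Since $I$ and $R_S$ have no common summand, $I=0$. Hence $Z(S)$ is the orbit closure of $R_S\in\operatorname{add}U$.

**Step 4: $[S]=\varphi_{R_S}$.** Put $f=\varphi_{R_S}-[S]$ and $g=g(S)$. Give an exponent $a$ the degree $h(a,\theta)$.

By (5.1), the expansion of $[S]$ in the cluster $T$ is the monomial with exponent $g$ plus terms of smaller degree. Its expansion in $T^-$ is the monomial with exponent $g$ plus terms of larger degree.

The same holds for $\varphi_{R_S}$. Indeed, apply Lemma 3.3 with $Y=R_{S'}$, and use (2.5). The exponent $g$ has coefficient $1$ in both expansions. Any other exponent $a$ satisfies $h(a-g,g(S'))\le0$ in the cluster $T$, and $h(g(S'),a-g)\le0$ in the cluster $T^-$. These inequalities are strict at $\theta$. Finally $h(\theta,a-g)=-h(a-g,\theta)$, because $a-g$ has weight zero.

So all terms of $f$ have degree less than $h(g,\theta)$ in the cluster $T$, and greater than $h(g,\theta)$ in the cluster $T^-$.

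Suppose $f\ne0$. The classes of simple modules span $\mathcal A$, so by Lemma 3.1(c) we can write
$$f\,[S_0]=\sum_ic_i[S_i],$$
with $S_0\in\mathcal S$, distinct $S_i\in\mathcal S$, and $c_i\ne0$. Put $m_i=h(g(S_i)-g(S_0),\theta)$. By (5.1), the highest degree of $f$ in the cluster $T$ is $\max m_i$, and its lowest degree in $T^-$ is $\min m_i$. Hence
$$\max m_i<h(g,\theta)<\min m_i,$$
which is impossible. So $f=0$. Taking $S=L$ proves part 1. ∎

## 6. Proof of Theorem A, parts 2–4

Keep $\mathcal S$, $U$ and $\theta$ from Section 5. By Step 4, the specialization of $\iota_{\mathcal S}$ at $t^{1/2}=1$ is the expansion in the monomials $\varphi_U^a$. Write $p_V(Z)$ and $\check p_V(Z)$ for generic values on a component $Z$.

**Proposition 6.1.** *For every simple $N$,*
$$p_{\mathcal S}(N)=p_U(Z(N)),\qquad \check p_{\mathcal S}(N)=\check p_U(Z(N)).$$

*Proof.* **Step 1: labelling components by $p_V$.** Let $V$ be cluster-tilting and put $\Gamma_V=\{p_V(Y):Y\in\mathcal C\}$. This is a monoid.

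Fix $p\in\Gamma_V$. The modules with $p_V(Y)=p$ all have the same dimension vector, so their minimal resolutions have bounded size. After adding trivial summands, they are exactly the cokernels of the injections $V^1\to V^0$ for one fixed pair $V^1,V^0$. They therefore form an irreducible set. It follows that distinct components have distinct values of $p_V$.

By Lemma 3.3, $p_V(Y)$ is the unique exponent of $\varphi_Y$ maximizing $h(\eta,-)$, whenever $\eta$ is a combination of all the $g(V_j)$ with positive coefficients. So the basis elements $\varphi_Z$ have distinct top exponents. Expanding in this basis shows that any element of $\mathcal A$ with a unique top exponent shares it with some $\varphi_Z$.

Thus each $p\in\Gamma_V$ is the generic value of $p_V$ on a unique component $Z_p^V$. By irreducibility, this component contains every module with $p_V(Y)=p$. Note that $\Gamma_T=\Gamma$.

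Apply this with $V=U$ and $\eta=\theta$. By (3.2), $p_{\mathcal S}(N)$ is the unique top exponent of $[N]$, so it lies in $\Gamma_U$. Let $\Gamma_V(\beta)$ be the finite set of elements of weight $\beta$. Its size is the number of simple modules of weight $\beta$. Since $p_{\mathcal S}$ is injective, it follows that
$$N\mapsto p_{\mathcal S}(N)\quad\text{and}\quad N\mapsto p_U(Z(N))\tag{6.1}$$
are both bijections from the simple modules of weight $\beta$ onto $\Gamma_U(\beta)$.

**Step 2: an asymptotic formula.** For $X\in\mathcal C$, let $G$ be the functor $\operatorname{Ext}^1(X,-)$ on $\operatorname{add}V$. A resolution of $Y$ gives
$$\hom(X,Y)=\hom(X,V^0)-\hom(X,V^1)+\dim\ker\big(G(V^1)\to G(V^0)\big).$$
For $p=g(V^0)-g(V^1)\in\Gamma_V$, define the integer
$$f_X^V(p)=\hom(X,V^0)-\hom(X,V^1)+\max_{G'\subseteq G}\big(\dim G'(V^1)-\dim G'(V^0)\big).$$
It depends only on $p$, and $f_X^V(np)=nf_X^V(p)$. We claim that, for sufficiently divisible $n$,
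$$\hom(X,Z_p^V)\ge f_X^V(p),\qquad \hom(X,Z_{np}^V)=nf_X^V(p).\tag{6.2}$$
The inequality follows by restricting the map to $G'$. For the equality, a general map $(V^1)^n\to(V^0)^n$ is injective, and its cokernel lies in $Z_{np}^V$. By (F), this cokernel attains the lower bound. By semicontinuity, so does a generic module of the component.

Now take $V=T$. By the 2-Calabi–Yau property, $G$ is dual to $\operatorname{Ext}^1(T,X)$. Equations (2.1) and (2.3) then give
$$f_X^T(p)=\max_dh(g(X)+Bd,p),$$
where $d$ runs over the dimension vectors of submodules of $\operatorname{Ext}^1(T,X)$.

The maximum is attained at a vertex $d$ of their convex hull. At a vertex there is only one submodule: two distinct ones would make $d$ the midpoint of the dimension vectors of their sum and their intersection. So the corresponding coefficient in (A2) is $1$, and
$$f_X^T(p)=\max\{h(a,p):a\text{ is an exponent of }\varphi_X\text{ in the cluster }T\}.\tag{6.3}$$

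**Step 3: removing the multiple $n$.** Fix $\beta$. For $p\in\Gamma_U(\beta)$, unimodularity of $h$ lets us define $\gamma(p)\in\mathbb Z^r$ by
$$h(\varepsilon_k,\gamma(p))=f_{T_k}^U(p)\qquad(1\le k\le r).$$
By (6.2), $g(Z_{np}^U)=n\gamma(p)$ for sufficiently divisible $n$. Since $\Gamma$ is saturated, $\gamma(p)\in\Gamma(\beta)$. Since $g$ is injective on components, $\gamma$ is injective.

So $\gamma$ and $p\mapsto g(Z_p^U)$ are two bijections $\Gamma_U(\beta)\to\Gamma(\beta)$. By (6.2),
$$h(\varepsilon_k,\gamma(p))\le h(\varepsilon_k,g(Z_p^U)).$$
The two sides have the same sum over $p$, so all these inequalities are equalities. Hence $\gamma(p)=g(Z_p^U)$.

In other words, if $Z=Z_p^U=Z_g^T$, then $Z_{np}^U=Z_{ng}^T$ for sufficiently divisible $n$. For $R\in\operatorname{add}U$, equations (2.4) and (6.2) now give
$$n\hom(R,Z)=\hom(R,Z_{np}^U)=\hom(R,Z_{ng}^T)=nf_R^T(g).\tag{6.4}$$

**Step 4: comparison.** Let $S\in\mathcal S$. Combine Lemma 3.1(d) for $T$, the equality $[S]=\varphi_{R_S}$, and equations (6.3) and (6.4). We obtain
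$$h(S,N)\ge f_{R_S}^T(g(N))=\hom(R_S,Z(N)).$$
Equivalently, $h(g(S),p_{\mathcal S}(N))\ge h(g(S),p_U(Z(N)))$.

By (6.1), the two sides have the same sum over the simple modules of weight $\beta$. So they are equal for each $N$. Since $g(\mathcal S)$ generates $\mathbb Z^r$, the first formula of the proposition follows.

**Step 5: the second formula.** Repeat Steps 1–4 with coresolutions in place of resolutions, $\check p$ in place of $p$, and $T^-$ in place of $T$. Exchange the two arguments of $h$ and of $\hom$ throughout. Three points need checking.

- The surjections $\check V^0\to\check V^1$ with kernel in $\mathcal C$ form an open set, because membership in $\mathcal C$ is an open condition. This gives the irreducibility in Step 1 and the genericity in Step 2.
- The functor $G$ is now $\operatorname{Ext}^1(-,X)$, and
$$\hom(Y,X)=\hom(\check V^0,X)-\hom(\check V^1,X)+\dim\ker\big(G(\check V^1)\to G(\check V^0)\big).$$
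The resulting bound is $\max_dh(p,a(d))$, with $a(d)$ as in (A2). Since $T^-$ is reachable, the analogue of (6.3) holds for it.
- By (2.5) and (3.3), $\check p_{T^-}=g$ in both categories. So its image is again the saturated monoid $\Gamma$, and it takes the same value on $N$ and $Z(N)$.

In Step 3, the basis $g(T_k^-)$ replaces the basis $\varepsilon_k$. The rest of Steps 3 and 4 is unchanged. ∎

Now put $R=R_L$ and $p=p_{\mathcal S}(N)$.

*Part 4.* The two formulas follow from Proposition 6.1, (2.4) and (3.1). By (2.1), they give $\mathfrak d(L,N)=\operatorname{ext}(R,Z(N))$. The simplicity criterion then follows from (M1).

*Part 2.* Let $Y$ be generic in $Z(N)$. The functor $\operatorname{Hom}(U,-)$ is exact on every sequence $0\to R\to E\to Y\to0$. So $p_U(E)=p+g(L)$, and $E$ lies in $Z^U_{p+g(L)}$. This component is therefore $Z(N)*Z(L)$. By Lemma 3.1(b) and Proposition 6.1, it is also $Z(N\nabla L)$. The other formula follows in the same way, using $\operatorname{Hom}(-,U)$ and $\check p$.

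*Part 3.* If $N=N'\nabla L$, then a generic module of $Z(N)$ contains $R$, by part 2. Conversely, suppose a generic $Y\in Z(N)$ contains $R$. Then $Y/R\in\mathcal C$ and $p_U(Y/R)=p-g(L)$. By (6.1), this vector equals $p_{\mathcal S}(N')$ for some simple $N'$. Lemma 3.1(b) gives $N'\nabla L\cong N$. ∎

## 7. Proof of Corollary B

By [BK, Ro], the affine Hecke modules considered in [Va] are equivalent, compatibly with induction, to the finite-dimensional nilpotent quiver Hecke modules of type $A_\infty$. Any finite set of them lives in some type $A_m$. Take $w=w_0$, with the reduced word that orders the segments lexicographically.

The cuspidal modules are then the one-dimensional segment modules, so the PBW parameter of $M_\Delta$ is $\Delta$. On the preprojective side, the root modules are the interval representations of the quiver $i\to i+1$. The modules with parameter $\Delta$ are those whose restriction to this quiver is the direct sum of the intervals in $\Delta$. They form the conormal bundle whose closure is $Z_\Delta$. Hence $Z(M_\Delta)=Z_\Delta$.

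Part 1 of Theorem A shows that real implies rigid, and part 2 gives the cosocle formula. That rigid implies real is [Dr, Theorem 1]. ∎
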